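\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\tref}[1]{Theorem~\ref{#1}}
\newcommand{\pref}[1]{Proposition~\ref{#1}}
\newcommand{\lref}[1]{Lemma~\ref{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\md}{\operatorname{md}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title{Busemann spaces without normed flats}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite-dimensional Busemann space is CAT(0) unless it contains
a triangle of a non-Euclidean normed plane. In particular, negative upper
curvature bounds in the sense of Busemann and in the sense of Alexandrov
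coincide in finite dimensions.
\end{abstract}

\maketitle

\section{Introduction}
A geodesic metric space $X$ is called a {\bf Busemann space} if in every
geodesic triangle $xyz$ the midpoints $y',z'$ of the sides $xy,xz$ satisfy
\begin{equation}\label{mid}
d(y',z')\leq \tfrac12\, d(y,z).
\end{equation}
Equivalently, the distance between any two linearly parametrized geodesics is a
convex function (\cite{Bu}, \cite{Pa}). The space has {\bf negative Busemann
curvature} if, in addition, \eqref{mid} is strict whenever $x,y,z$ do not lie on
one geodesic. For $\kappa<0$, it has {\bf Busemann curvature $\leq\kappa$} if
$d(y',z')$ never exceeds the corresponding distance in the comparison triangle in
the plane of curvature $\kappa$. Examples of Busemann spaces are CAT(0) spaces,
strictly convex normed spaces, and CAT(0) cube complexes with their
$\ell^p$-metrics, $1<p<\infty$ (\cite{HHP}).

Busemann's condition and Alexandrov's CAT condition are the two classical
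definitions of non-positive curvature for metric spaces. The first was designed
to include Finsler geometry, while the second forces the space to be Euclidean
at small scales. Ivanov and Lytchak asked whether every Busemann space is
nevertheless closely related to a CAT(0) space (\cite[Question 1]{IL}).

We determine exactly what can prevent a finite-dimensional Busemann space from
being CAT(0). In negative curvature, the answer is that nothing can.

\begin{thm}\label{negative}
Let $X$ be a finite-dimensional geodesic metric space. If $X$ has negative
Busemann curvature, then $X$ is CAT(0). For every $\kappa<0$, the space $X$ has
Busemann curvature $\leq\kappa$ if and only if it is CAT($\kappa$).
\end{thm}

Here $X$ is {\bf finite-dimensional} if the topological dimensions of its
compact subsets are bounded. We do not assume that $X$ is complete or locally
compact. Geodesics may branch and need not be extendable.

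To state the main theorem we need one definition.

\begin{defn}
A {\bf flat triangle} in $X$ is a convex subset isometric to a non-degenerate
solid triangle in a normed plane. It is {\bf non-Euclidean} if the norm does not
come from a scalar product.
\end{defn}

\begin{thm}\label{main}
A finite-dimensional Busemann space is CAT(0) if and only if it contains no
non-Euclidean flat triangle.
\end{thm}

Since balls are convex, the theorem localizes: the points without a CAT(0)
neighborhood form the closure of the union of all non-Euclidean flat triangles.
For the same reason both theorems hold for all proper geodesically complete
spaces, because bounded sets in such Busemann spaces are doubling.

\tref{main} follows from a more precise result, which says where the triangles
are. A {\bf piece} of dimension $n$ in $X$ is a bi-Lipschitz image of a compact
subset of $\R^n$ of positive measure. By a theorem of Kirchheim, a piece has a
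tangent norm at almost every point. We call the piece {\bf non-Euclidean} if
almost all of these norms are non-Euclidean.

\begin{thm}\label{tech}
Let $X$ be a Busemann space and let $K$ have maximal dimension among the
non-Euclidean pieces in $X$. Then $K$ contains the three vertices of a
non-Euclidean flat triangle.
\end{thm}

\begin{rem}
The assumption on the dimension cannot be dropped. In Subsection \ref{example} we
construct a compact space of negative Busemann curvature that is not CAT(0).
Nor can triangles be replaced by planes. Take a torus modelled on a strictly
convex non-Euclidean normed plane, and a double cover branched at two points.
Its universal covering is a Gromov hyperbolic Busemann space which is not CAT(0)
(the local model is an example from \cite{IL}).
\end{rem}

The closest earlier result concerns smooth Finsler manifolds. Ivanov and Lytchak
proved that a Busemann convex Finsler metric is affinely equivalent to a
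Riemannian one (\cite{IL}; see \cite{KS} for Hilbert geometries). Together with
the description of affine images of Riemannian manifolds (\cite{Sz}, \cite{Ly}),
this gives \tref{main} for such metrics. That route uses the Jacobi equation and
the theorems of de Rham and Berger--Simons, and the affine equivalence is false
for singular spaces (\cite{IL}). For general Busemann spaces, Foertsch, Lytchak
and Schroeder showed that the failure of the CAT(0) condition produces a
non-Euclidean norm in an infinitesimal limit (\cite{FLS}). The point of
\tref{main} is that such a norm is found in the space itself. Tangent norms and
the local structure of Busemann spaces have been studied in \cite{Kl} and, under
additional assumptions, in \cite{An}, \cite{FG1}, \cite{FG2}, \cite{FT}. We do
not answer the question of Ivanov and Lytchak for spaces that contain
non-Euclidean flat triangles.

In the proof, the maximality of $K$ serves as a substitute for smoothness. It
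provides logarithm maps at almost all points of $K$, and a space of Jacobi fields
of the correct dimension along many geodesics. Along these geodesics the tangent
norm turns out to be parallel, as in \cite{Ly} and \cite{IL}. A triangle with
three such sides is flat as soon as two sides are suitably aligned at a vertex.
Alignment may be a condition of positive codimension, and the last step is to
show that it can be achieved with three generic sides.

Section \ref{basics} constructs the logarithms and Section \ref{parallel} the
parallel translation. Section \ref{norms} contains two lemmas on normed spaces.
We prove \tref{tech} in Section \ref{mainsec}, and deduce the other theorems in
Section \ref{conclusion}.

\section{Basics}\label{basics}

\subsection{Setting}
Let $X$ be a Busemann space. By $t\mapsto\sigma_t(x,y)$, $t\in[0,1]$, we denote
the unique geodesic from $x$ to $y$. Then
\begin{equation}\label{convex}
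d(\sigma_t(x,y),\sigma_t(x',y'))\leq(1-t)\,d(x,x')+t\,d(y,y').
\end{equation}

Let $E\subset\R^m$ be measurable and let $F:E\to X$ be Lipschitz. We can embed
$F(E)$ into $\ell^\infty$ and extend $F$ to $\R^m$. By \cite{Ki}, for almost
every $a$ there is a semi-norm $\md F_a$, the {\bf metric differential}, with
$$d(F(b),F(c))=\md F_a(b-c)+o(|b-a|+|c-a|).$$
We consider metric and ordinary differentials of Lipschitz maps on $E$ only at
density points of $E$, where they do not depend on the extension. The following
facts are standard.
\begin{itemize}
\item[(L1)] Up to a null set, the set where $\md F$ is a norm is a countable
union of compact sets on which $F$ is bi-Lipschitz (\cite[Lemma 4]{Ki}).
\item[(L2)] If $\pi:E\to\R^m$ is Lipschitz, then almost all of $\pi(E)$ is
covered by countably many compact sets on which $\pi$ has a Lipschitz right
inverse. This follows from (L1) and the area formula.
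\item[(L3)] If uniformly Lipschitz maps $E\to\R^l$ converge uniformly, then the
minors of their differentials converge weakly$^*$ in $L^\infty(E)$ to those of
the limit. (Extend the maps by McShane's formula and use \cite[Theorem 8.20]{Da}.)
\end{itemize}
The sets to which we apply Fubini's theorem are Borel or analytic, hence measurable.

The {\bf rank} of a semi-norm is the codimension of its kernel. A semi-norm is
{\bf Euclidean} if its square is a quadratic form. The non-Euclidean semi-norms
form an open set and have rank at least two. We identify a piece $K$ with its
parameter set in $\R^n$. The tangent norm $N_y$ at $y\in K$ is the metric
differential of the parametrization.

\begin{lem}\label{slice}
If $\md F$ is non-Euclidean of rank $n$ on a set of positive measure, then $X$
contains a non-Euclidean piece of dimension $n$.
\end{lem}

\begin{proof}
On a subset of positive measure, a fixed coordinate $n$-plane is complementary
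to the kernel of $\md F$. The restriction of $\md F$ to this plane is a
non-Euclidean norm. By Fubini's theorem some parallel $n$-plane meets the subset
in positive measure, and we apply (L1) there.
\end{proof}

The next lemma is close to arguments in \cite{Kl}.

\begin{lem}\label{top}
Let $y$ be a density point of a piece $K$ of dimension $n$. Let
$\psi:X\to\R^n$ be Lipschitz, with $\psi(z)=z-y+o(|z-y|)$ for $z\in K$. Then
$\psi(X)$ is a neighborhood of $0$, and $X$ has a compact subset of dimension at
least $n$.
\end{lem}

\begin{proof}
Triangulate $Q=[-1,1]^n$ with mesh $\epsilon$. For small $r>0$ we find for each
vertex $v$ a point $\chi(v)\in K$ with $|\chi(v)-y-rv|\leq\epsilon r$ and
$|\psi(\chi(v))-rv|\leq2\epsilon r$. Extend $\chi$ over the skeleta by geodesic
coning, so that each simplex is mapped into the convex hull of the images of its
vertices. Balls are convex, so these hulls have diameter $O(\epsilon r)$. Thus
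$r^{-1}\psi\circ\chi$ is $\frac12$-close to the identity, if $\epsilon$ is small.
By Brouwer's theorem, every continuous map $\chi(Q)\to\R^n$ which is
$\frac r2$-close to $\psi$ has a zero. This gives the first claim. It also says
that $0$ is a stable value of $\psi$ on $\chi(Q)$, so $\dim\chi(Q)\geq n$
(\cite[Chapter VI]{HW}).
\end{proof}

\subsection{Logarithms}
From here to the end of Section \ref{mainsec}, $K$ is as in \tref{tech} and $n$
is its dimension. We are free to {\bf shrink} $K$, that is, to replace it by a
compact subset of positive measure. Replacing $X$ by the convex hull of $K$, we
assume that $X$ is separable. By \lref{slice}:
\begin{itemize}
\item[(M)] The metric differential of any Lipschitz map $E\to X$ is, at almost
every point, Euclidean or of rank at most $n$.
\end{itemize}

Let $(z_k)$ be dense in $X$ and set $f_k=d(z_k,\cdot)$. For a Lipschitz function
$f$ on $X$, let $df_y$ be the differential of $f|_K$ at $y$. As in \cite{AK},
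for almost all $y\in K$ we have
\begin{equation}\label{sup}
N_y(u)=\sup\nolimits_k\,(df_k)_y(u)\qquad\text{for all }u\in\R^n.
\end{equation}
Indeed, the inequality $\geq$ is clear. Fix $u$ and extend the $f_k|_K$ to $\R^n$
with a common Lipschitz constant. On almost every line parallel to $u$, points
$y$ and $y+su$ of $K$ with $s>0$ satisfy
$$d(y,y+su)=\sup\nolimits_k\,(f_k(y+su)-f_k(y))\leq
\int_0^s\sup\nolimits_k\,(df_k)_{y+\tau u}(u)\,d\tau.$$
Dividing by $s$ at a Lebesgue point, we obtain the other inequality.

\begin{lem}\label{endpoint}
Let $z\in X$ and set $F_t=\sigma_t(\cdot,z):K\to X$. If $t_j\downarrow0$, then
$\md(F_{t_j})_y\to N_y$ for almost all $y\in K$.
\end{lem}

\begin{proof}
By \eqref{convex}, the semi-norms $\md(F_{t_j})_y/(1-t_j)$ increase with $j$ to a
limit $p_y\leq N_y$. The differentials of $f_k\circ F_{t_j}$ are bounded by $p_y$
and converge weakly$^*$ to $df_k$. Hence $(df_k)_y\leq p_y$ almost everywhere,
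and $p_y=N_y$ by \eqref{sup}.
\end{proof}

For a convex Lipschitz function $f$ on $X$, let $\partial_zf(y)$ be the right
derivative of $t\mapsto f(\sigma_t(y,z))$ at $0$. It is at most $f(z)-f(y)$.
By \eqref{convex} it is Lipschitz in $z$, with the same constant as $f$.

After shrinking $K$ and renumbering, $df_1,\dots,df_n$ are linearly independent
at all points of $K$. We define the {\bf logarithm} $\ell_y:X\to\R^n$ by
$$(df_i)_y(\ell_yz)=\partial_zf_i(y),\qquad i=1,\dots,n.$$

\begin{prop}\label{log}
Let $f$ be a convex Lipschitz function on $X$. For almost every $y\in K$ we have
$\partial_zf(y)=df_y(\ell_yz)$ for all $z\in X$.
\end{prop}

\begin{proof}
Both sides are continuous in $z$, so we may fix $z$. Set $f_0=f$,
$F(y,t)=\sigma_t(y,z)$ and $u_i=f_i\circ F$ on $K\times[0,1]$, for
$0\leq i\leq n$. Choose $t_j\downarrow0$ such that, for almost all $y$, the $u_i$
are differentiable at $(y,t_j)$, and $\md F$ exists there and obeys the
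alternative in (M).

By \lref{endpoint}, for almost all $y$ the semi-norm $\md F_{(y,t_j)}$ is
non-Euclidean for large $j$. It then has a non-trivial kernel, on which all
$du_i$ vanish. Thus the Jacobian determinant of $(u_0,\dots,u_n)$ at $(y,t_j)$
tends to $0$, boundedly and almost everywhere.

Expand this determinant along the column of $t$-derivatives. By convexity, the
entries $\partial_tu_i(y,t_j)$ converge boundedly to $\partial_zf_i(y)$. By (L3),
the cofactors converge weakly$^*$ to those formed from the $df_i$. Therefore the
matrix with rows $((df_i)_y,\partial_zf_i(y))$, $0\leq i\leq n$, is singular for
almost all $y$. Its last $n$ rows are independent and annihilate
$(\ell_yz,-1)$. Hence so does the first row.
\end{proof}

\begin{lem}\label{properties}
For almost all $y\in K$ the following holds.
\begin{enumerate}
\item The map $\ell_y:X\to(\R^n,N_y)$ is $1$-Lipschitz. It satisfies
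$N_y(\ell_yz)=d(y,z)$ and $\ell_y\sigma_t(y,z)=t\,\ell_yz$.
\item We have $\ell_yz=z-y+o(|z-y|)$ for $z\in K$, and $\ell_y(X)$ is a
neighborhood of $0$.
\item The norm $N_y$ is strictly convex.
\end{enumerate}
\end{lem}

\begin{proof}
Let $y$ be a density point at which \eqref{sup} holds and at which \pref{log}
holds for all $f_k$. Then
$$N_y(\ell_yz-\ell_yz')=\sup\nolimits_k\,(\partial_zf_k(y)-\partial_{z'}f_k(y))
\leq d(z,z').$$
Since $\ell_yy=0$ and $\partial_{z_k}f_k(y)=-d(y,z_k)$, we get
$N_y(\ell_yz)=d(y,z)$ for $z=z_k$, and hence for all $z$. Homogeneity is clear
from the definition. This proves (1).

For $z\in K$, the inequality $\partial_zf_k(y)\leq f_k(z)-f_k(y)$ gives
$$(df_k)_y(\ell_yz-(z-y))\leq o(|z-y|).$$
The maximum of finitely many of the $(df_k)_y$ is at least $\frac12N_y$. This
and \lref{top} prove (2).

Let $u,u'$ be short vectors with $N_y(u)=N_y(u')=\frac12N_y(u+u')$. Choose $z,z'$
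with $\ell_yz=-u$ and $\ell_yz'=u'$. By (1), $y$ is the midpoint of $z$ and $z'$.
Convexity of $f_k$ gives $(df_k)_y(u-u')\leq0$ for all $k$. Thus $u=u'$.
\end{proof}

We shrink $K$ so that, at every $y\in K$, the norm $N_y$ is non-Euclidean and
\eqref{sup}, \lref{properties}, and \pref{log} for all $f_k$ hold. By Lusin's
theorem we may also assume that $y\mapsto N_y$ and all maps $y\mapsto\ell_yz_k$
are continuous. Then $(y,z)\mapsto\ell_yz$ is continuous on $K\times X$.

\subsection{First variation}
The distance function is differentiable at almost all $(a,b)\in K\times K$. We
write its differential as
$$(u,w)\mapsto\xi^+_{ab}(w)-\xi^-_{ab}(u).$$
Then $|\xi^-_{ab}|\leq N_a$ and $|\xi^+_{ab}|\leq N_b$.

\begin{lem}\label{first}
For almost every $(a,b)\in K\times K$, all $a',b'\in X$ satisfy
\begin{equation}\label{var}
d(a',b')\geq d(a,b)+\xi^+_{ab}(\ell_bb')-\xi^-_{ab}(\ell_aa').
\end{equation}
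\end{lem}

\begin{proof}
By Fubini's theorem we may assume that \pref{log} holds for $d(\cdot,b)$ at $a$
and for $d(a,\cdot)$ at $b$. For some $\epsilon>0$ there are $a'',b''$ with
$\ell_aa''=-\epsilon\,\ell_aa'$ and $\ell_bb''=-\epsilon\,\ell_bb'$. By
\lref{properties}(1), $d(a'',a')=d(a'',a)+d(a,a')$. So there is a linearly
parametrized geodesic $\alpha$ passing through $a'',a,a'$ at the times
$-\epsilon,0,1$. Define $\beta$ in the same way for $b$. The function
$\varphi(t)=d(\alpha(t),\beta(t))$ is convex. For $t\downarrow0$,
\eqref{convex} gives
\begin{align*}
\varphi(-t)&\leq\tfrac12\,d(\alpha(-2t),b)+\tfrac12\,d(a,\beta(-2t))\\
&=\varphi(0)+t\,\xi^-_{ab}(\ell_aa')-t\,\xi^+_{ab}(\ell_bb')+o(t).
\end{align*}
The claim follows from $\varphi(1)-\varphi(0)\geq(\varphi(0)-\varphi(-t))/t$.
\end{proof}

Taking $a'=b'=b$ and $a'=b'=a$ in \eqref{var}, we see that
\begin{equation}\label{support}
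\xi^-_{ab}(\ell_ab)=d(a,b)=\xi^+_{ab}(-\ell_ba).
\end{equation}

\section{Parallel translation}\label{parallel}

In \cite{IL}, the linear parallel translation of a Busemann convex Finsler
manifold is shown to be isometric by a Taylor expansion of Jacobi fields. We have
no Jacobi equation, and use a volume estimate instead. In the next lemma one
should think of $\mathcal J$ as the space of Jacobi fields, given by their
boundary values, and of $q_t(J)$ as the length of $J$ at time $t$.

\begin{lem}\label{linear}
Let $q_t$, $t\in[0,1]$, be semi-norms of rank at most $n$ on
$\mathcal J=\R^n\times\R^n$, such that $t\mapsto q_t(J)$ is continuous and convex
for every $J$. Assume that $q_0(u,w)=N_0(u)$ and $q_1(u,w)=N_1(w)$ for norms
$N_0,N_1$, and that $q_t$ is a norm on $L=\{0\}\times\R^n$ for $t>0$.
\begin{enumerate}
\item For $r\neq s$ we have $\mathcal J=\ker q_r\oplus\ker q_s$.
\item Let $\xi_0,\xi_1$ be linear forms on $\R^n$ and set
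$\lambda_t(u,w)=(1-t)\xi_0(u)+t\xi_1(w)$. If $|\lambda_t|\leq q_t$ for all $t$,
then there is a linear isometry $P:(\R^n,N_0)\to(\R^n,N_1)$ with
$\xi_1\circ P=\xi_0$.
\end{enumerate}
\end{lem}

\begin{proof}
All kernels have dimension $n$. For $t>0$ let $J(t)\in L$ be the projection of
$J$ along $\ker q_t$, so that $q_t(J)=q_t(J(t))$. By convexity, for $s,t$ in a
compact subinterval of $(0,1)$ we have
\begin{equation}\label{loglip}
q_s\leq(1+C|s-t|)\,q_t\quad\text{on }L.
\end{equation}

(1) If $J$ lies in two of the kernels, then the zero set of $t\mapsto q_t(J)$ is
a non-degenerate closed interval. Suppose it has an endpoint $m\in(0,1)$. Choose
$r,s$ close to $m$ with midpoint $m$, such that $J(r)=0\neq J(s)$. Convexity,
applied to $J-J(s)\in\ker q_s$, gives $q_m(J(s))\leq\frac12q_r(J(s))$. This
contradicts \eqref{loglip}. So the zero set is $[0,1]$, and $J=0$.

(2) Let $r=m-\delta$ and $s=m+\delta$ lie in a fixed compact subinterval of
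$(0,1)$, with $\delta>0$ small. By (1), the values $J(r),J(s)$ can be prescribed
arbitrarily and determine $J$. So there are linear maps $P,Q:L\to L$ with
$$J(m)=\tfrac12\,(PJ(r)+QJ(s)).$$
For $J\in L$ we have $J(t)=J$ for all $t$, whence $P+Q=2\,\mathrm{Id}$. Taking
$J(s)=0$, we see from convexity that $P:(L,q_r)\to(L,q_m)$ is $1$-Lipschitz.
Since $\lambda_t$ is affine in $t$ and vanishes on $\ker q_t$, we also see that
$\lambda_m\circ P=\lambda_r$ on $L$. Likewise $Q:(L,q_s)\to(L,q_m)$ is
$1$-Lipschitz.

By \eqref{loglip}, every complex eigenvalue $\beta$ of $P$ satisfies
$|\beta|\leq1+C\delta$ and $|2-\beta|\leq1+C\delta$. Hence
$|\operatorname{Re}\beta-1|\leq C\delta$ and
$|\beta|\cdot|2-\beta|\geq1-C^2\delta^2$. It follows that
$$|\det P\cdot\det Q|\geq(1-C^2\delta^2)^n.$$
Let $B_t$ be the unit ball of $(L,q_t)$ and put $c(t)=\log\vol B_t$. The function
$c$ is locally Lipschitz. The numbers $\Jac P=\vol(PB_r)/\vol B_m$ and
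$\Jac Q=\vol(QB_s)/\vol B_m$ are at most $1$. Therefore
\begin{equation}\label{jac}
\log\Jac P\geq\log(\Jac P\cdot\Jac Q)\geq c(r)-2c(m)+c(s)-C'\delta^2.
\end{equation}

Now let $0<a<b<1$. Divide $[a,b]$ into intervals of equal length $\delta$ and
compose the corresponding maps $P$. We obtain a $1$-Lipschitz map
$P_\delta:(L,q_a)\to(L,q_b)$ with $\lambda_b\circ P_\delta=\lambda_a$. The second
differences in \eqref{jac} telescope, and so
$$\log\Jac P_\delta\geq(c(b+\delta)-c(b))-(c(a+\delta)-c(a))-C'\delta.$$
The right side tends to $0$ with $\delta$. Any limit of the $P_\delta$ maps $B_a$
into $B_b$ with full volume, and is thus an isometry.

We have shown that the normed spaces $\mathcal J/\ker q_t$ with the forms
$\lambda_t$ are all isometric, for $0<t<1$. By (1), each of them is identified
with both factors of $\R^n\times\R^n$. Let $t\to0$ on the first factor and
$t\to1$ on the second. A limit of the isometries is the required map.
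\end{proof}

\begin{defn}
A pair $(a,b)$ of distinct points of $K$ is {\bf good} if the conclusion of
\lref{first} holds for it, and there is a linear isometry
$P:(\R^n,N_a)\to(\R^n,N_b)$ with $\xi^+_{ab}\circ P=\xi^-_{ab}$. By $G_a$ we
denote the set of all $b$ such that $(a,b)$ is good and $\ell_a|_K$ has an
invertible differential at $b$.
\end{defn}

If $(a,b)$ is good, so is $(b,a)$. By \eqref{support} and strict convexity,
\begin{equation}\label{type}
P(\ell_ab)=-\ell_ba.
\end{equation}

\begin{prop}\label{good}
For almost all $a\in K$, the origin is a density point of $\ell_a(G_a)$.
\end{prop}

\begin{proof}
Almost all pairs $(a,b)$ have the following properties. The points $a,b$ are
distinct density points of $K$, \lref{first} holds, and $\ell_a|_K$ has a
differential $D$ at $b$. For all rational $t\in[0,1]$, the map
$\sigma_t:K\times K\to X$ has a metric differential $q_t$ at $(a,b)$ which obeys
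the alternative in (M). Finally, $q_{1/j}(u,0)\to N_a(u)$ and
$q_{1-1/j}(0,w)\to N_b(w)$, by \lref{endpoint}. Consider such a pair.

As a limit of rescaled distances between geodesics, $q_t(u,w)$ is convex in $t$.
Moreover, $q_t(u,0)\leq(1-t)N_a(u)$ and $q_t(0,w)\leq tN_b(w)$. Thus $q_t$ extends
to a convex family which is continuous on all of $[0,1]$, with
$q_0(u,w)=N_a(u)$ and $q_1(u,w)=N_b(w)$. From
$\ell_a\sigma_t(a,\cdot)=t\ell_a$ we get
\begin{equation}\label{pinch}
N_a(Dw)\leq t^{-1}q_t(0,w)\leq N_b(w).
\end{equation}
Choose $\epsilon=\epsilon(a)\in(0,1)$ such that all norms between
$(1-\epsilon)N_a$ and $(1+\epsilon)N_a$ are non-Euclidean. We claim that
$b\in G_a$, provided
\begin{equation}\label{close}
N_a\circ D\geq(1-\epsilon)N_a\quad\text{and}\quad N_b\leq(1+\epsilon)N_a.
\end{equation}

In this case $q_t(0,\cdot)$ is a non-Euclidean norm for $t>0$, by \eqref{pinch}.
So $q_t$ has rank at most $n$ for rational $t$, and by continuity for all $t$.
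Hence \lref{linear} applies. For rational $t\in(0,1)$ consider the functions
$g=d(a,\sigma_t(\cdot,\cdot))$ and $g'=d(b,\sigma_t(\cdot,\cdot))$ on $K\times K$.
To first order at $(a,b)$, both are invariant under translations in $\ker q_t$.
We have
$$g(a,\cdot)=t\,d(a,\cdot),\qquad g'(\cdot,b)=(1-t)\,d(\cdot,b),$$
and $\ker q_t$ is complementary to both factors, by \lref{linear}(1). So $g$ and
$g'$ are differentiable at $(a,b)$. Their sum is minimal there, whence $dg=-dg'$.
It follows that $dg(u,w)=(1-t)\xi^-_{ab}(u)+t\xi^+_{ab}(w)$. Since
$|dg|\leq q_t$, \lref{linear}(2) proves the claim.

Now fix a generic $a$, and let $B_r$ be the $N_a$-ball of radius $r$ around $a$
in $\R^n$. A Lipschitz extension of $\ell_a|_K$ to $\R^n$ has the identity as its
differential at $a$. By Brouwer's theorem, it maps $B_r$ onto a set containing
the ball of radius $r-o(r)$ around $0$. Thus $\ell_a(K\cap B_r)$ covers $B_r-a$
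up to a set of measure $o(r^n)$. By the area formula,
$$\int_{K\cap B_r}|\det D|\,db\geq\vol B_r-o(r^n).$$
On the other hand, $N_a\circ D\leq N_b\leq(1+o(1))N_a$ uniformly on $K\cap B_r$,
so $|\det D|\leq1+o(1)$. For each $\eta>0$ we therefore have $|\det D|\geq1-\eta$
outside a set of measure $o(r^n)$. A linear map of norm at most $1+\eta$ with such
a determinant is close to an isometry. So \eqref{close} holds on $K\cap B_r$
outside a set of measure $o(r^n)$. The image of that set under $\ell_a$ has
measure $o(r^n)$ as well, and the proposition follows.
\end{proof}

In particular, some $G_a$ has positive measure. We shrink $K$ for the last time,
to a subset of this $G_a$. Then all spaces $(\R^n,N_y)$, $y\in K$, are isometric
to one strictly convex non-Euclidean normed space $(V,N)$. From now on the sets
$G_a$ and \pref{good} refer to the new $K$.

\section{Remarks on normed spaces}\label{norms}

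\subsection{Aligned vectors}
Let $H$ be the group of linear isometries of $V$. A vector $w\neq0$ is
{\bf smooth} if $N$ is differentiable at $w$, and then $\xi_w$ denotes the
differential. Almost all vectors are smooth. For smooth $w$ set
$$h_w(v)=\max\{\xi_{w'}(v): w'\in Hw\}.$$
The function $h_w$ is convex, $1$-Lipschitz and $H$-invariant. (In symmetric
spaces, such functions define the polyhedral Finsler metrics of \cite{KL}.) We
say that $w'\in Hw$ is {\bf aligned} with $v$ if it realizes the maximum.

By strict convexity, the equivariant map $w'\mapsto\xi_{w'}$ is injective on
$Hw$, hence a diffeomorphism between two orbits. So if $h_w$ is differentiable at
$v$, exactly one vector $\omega_w(v)\in Hw$ is aligned with $v$, and it is a
Lipschitz function of $(dh_w)_v$. For $k,k'\in H$ and $s,t>0$ we have
\begin{equation}\label{equiv}
\omega_{sk'w}(tkv)=sk\,\omega_w(v).
\end{equation}

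Call a pair $(v,w)$ {\bf non-Euclidean} if the function $N(\beta w-\alpha v)^2$
on the quadrant $\alpha,\beta\geq0$ is not the restriction of a quadratic form.
This is an open condition. Let $\Omega$ be the set of $(v,w)\in V\times V$ such
that
\begin{itemize}
\item $w$ is smooth and $h_w$ is differentiable at $v$;
\item $\omega_w(v')-\omega_w(v)=O(|v'-v|)$, for $v'$ in the domain of $\omega_w$;
\item the pair $(v,\omega_w(v))$ is non-Euclidean.
\end{itemize}
The first two conditions hold almost everywhere, by Alexandrov's theorem on
second derivatives of convex functions (\cite[Theorem 13.51]{RW}). By
\eqref{equiv}, $\Omega$ is invariant under $H\times H$ and under positive
rescalings of either vector. For fixed $w$, the second condition shows that
$\{v:(v,w)\in\Omega\}$ is a countable union of Borel sets on which $\omega_w$ is
Lipschitz.

\begin{lem}\label{omega}
The set $\Omega$ has positive measure. Under the map
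$(v,w)\mapsto\omega_w(v)$, preimages of null sets are null sets.
\end{lem}

\begin{proof}
Let $|\cdot|$ be the Euclidean norm given by the John ellipsoid of the unit ball
of $N$. It is $H$-invariant and $N\leq|\cdot|$. By John's theorem the contact
points, where $N=|\cdot|=1$, span $V$. Let $v_0$ minimize $N$ on the Euclidean
unit sphere, so that $N(v_0)<1$. Let $w_0$ be a contact point with the largest
scalar product with $v_0$. This product is positive.

On the plane spanned by $v_0$ and $w_0$, the function $N^2$ is not a quadratic
form. Otherwise $v_0$ and $w_0$ would be eigenvectors for different eigenvalues,
and hence orthogonal. As $\epsilon\downarrow0$, the cones spanned by $w_0$ and
$-(w_0+\epsilon v_0)$ increase to a dense subset of a half-plane. So for some
$\epsilon>0$ and $v_1=w_0+\epsilon v_0$, the pair $(v_1,w_0)$ is non-Euclidean.

Every contact point $w$ is smooth, with $\xi_w=\langle w,\cdot\rangle$. By the
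choice of $w_0$, it is the only vector in $Hw_0$ aligned with $v_1$. If smooth
vectors $w$ tend to $w_0$, then $\xi_w\to\xi_{w_0}$. Consequently
$\omega_w(v)\to w_0$ as $(v,w)\to(v_1,w_0)$. So almost all pairs near $(v_1,w_0)$
lie in $\Omega$.

Let $B$ be the unit ball of $V$, and let $\mu$ be the image of the Lebesgue
measure on $B\times B$ under $(v,w)\mapsto\omega_w(v)$. By \eqref{equiv}, $\mu$
is $H$-invariant. Since $\omega_w(v)\in Hw$, it agrees on $H$-invariant sets with
a multiple of the Lebesgue measure on $B$. Averaging over $H$, we see that the
two measures coincide. The second claim follows by rescaling.
\end{proof}

\subsection{Recovering a frame from the norm}

\begin{lem}\label{frame}
Let $S\subset\R^n$ have full measure. The space of linear isomorphisms
$E:\R^n\to V$ is covered by countably many sets $H\cdot\Sigma$ with the following
property. The set $\Sigma$ is compact, and for some $c_1,\dots,c_m\in S$ the map
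$E\mapsto(N(Ec_1),\dots,N(Ec_m))$ is bi-Lipschitz on $\Sigma$.
\end{lem}

\begin{proof}
Fix an isomorphism $E_0$ and a complement $\mathfrak m$ of the Lie algebra
$\mathfrak h$ of $H$ in $\operatorname{End}(V)$. If an endomorphism $B$ satisfies
$\xi_u(Bu)=0$ for almost all $u$, then the Lipschitz function $N$ is invariant
under the flow $e^{tB}$, and $B\in\mathfrak h$. Hence there are smooth vectors
$u_j=E_0c_j$, with $c_1,\dots,c_m\in S$, such that
$B\mapsto(\xi_{u_j}(Bu_j))_j$ is injective on $\mathfrak m$.

A convex function is strictly differentiable wherever it is differentiable. So
$B\mapsto(N(u_j+Bu_j))_j$ is bi-Lipschitz on a small closed ball around $0$ in
$\mathfrak m$. Let $\Sigma$ consist of the maps $(\mathrm{Id}+B)E_0$ with $B$ in
this ball. Then $H\cdot\Sigma$ is a neighborhood of $E_0$, and countably many such
neighborhoods cover the space.
\end{proof}

\section{Main argument}\label{mainsec}

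For a smooth $w\in V$, we transfer $h_w$, $\omega_w$ and the condition
$(v,w)\in\Omega$ to vectors $v\in(\R^n,N_y)$ by a linear isometry with $V$. By
equivariance, the result does not depend on the isometry. For $x\in X$ we define
the radial vector field $W_x(y)=-\ell_yx$ on $K$.

\subsection{Aligned triangles are flat}

\begin{prop}\label{flat}
Let the three pairs formed by $x,y,y'\in K$ be good. Assume that
$(W_x(y),w)\in\Omega$ and $\ell_yy'=\omega_w(W_x(y))$ for some $w\in V$. Then
$x,y,y'$ are the vertices of a non-Euclidean flat triangle.
\end{prop}

\begin{proof}
Put $v=W_x(y)$, $v'=W_x(y')$, $u=\ell_yy'$, $l=d(y,y')$ and
$\xi^\pm=\xi^\pm_{yy'}$. The vector $u$ is smooth, so $\xi^-=\xi_u$ by
\eqref{support}. As $u$ is aligned with $v$, we have $\xi^-(v)=h_w(v)$. Since
$(y,y')$ is good, $\xi^+\leq h_w$. Since $(x,y)$ and $(x,y')$ are good,
\eqref{type} gives $h_w(v)=h_w(\ell_xy)$ and $h_w(v')=h_w(\ell_xy')$. Finally,
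$h_w\circ\ell_x$ is $1$-Lipschitz. Altogether,
$$\xi^+(v')\leq h_w(\ell_xy')\leq h_w(\ell_xy)+l=\xi^-(v)+l.$$
Set $y_t=\sigma_t(x,y)$ and $y'_t=\sigma_t(x,y')$. From \eqref{var} we get
$$d(y_t,y'_t)\geq l-(1-t)(\xi^+(v')-\xi^-(v))\geq tl.$$
By \eqref{convex}, $d(y_t,y_t')=tl$ for all $t\in[0,1]$.

We now argue as in the flat strip theorem (\cite{Bo}). For $0\leq s\leq t\leq1$
let $\tau(s,t)$ be the unique point at distance at most $sl$ from $y_t$ and at
most $(t-s)l$ from $y'_t$. It lies on the geodesic from $y_t$ to $y_t'$, and
$\tau$ is continuous. By \eqref{convex}, the two defining inequalities are
preserved when points are interpolated along a geodesic and parameters along a
segment. Hence $\tau$ sends linearly parametrized segments to linearly
parametrized geodesics, that is, $\tau$ is affine. For an affine map on a
Riemannian manifold, the velocities of the image geodesics define a parallel
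family of semi-norms (\cite[Theorem 1.5]{Ly}). Applying this in the open
parameter triangle, we find a semi-norm $\nu$ on $\R^2$ with
$d(\tau(p),\tau(p'))=\nu(p-p')$ for all $p,p'$.

It remains to see that $\nu$ is non-Euclidean, for then it is also a norm. Change
the affine coordinates so that $\tau$ sends $(0,0),(1,0),(0,1)$ to $y,x,y'$, and
set $\Lambda=\ell_y\circ\tau$. The function $(df_k)_y\circ\Lambda$ is the
directional derivative at the origin of the convex function $f_k\circ\tau$, and
so it is convex. Thus all $(df_k)_y$ are non-positive on each vector
$$\Lambda((1-t)p+tp')-(1-t)\Lambda(p)-t\Lambda(p').$$
By \eqref{sup} these vectors vanish. Therefore
$\Lambda(\alpha,\beta)=\beta u-\alpha v$, and
$$\nu(\alpha,\beta)=d(y,\tau(\alpha,\beta))=N_y(\beta u-\alpha v)$$
on the parameter triangle. The pair $(v,u)$ is non-Euclidean, hence so is $\nu$.
\end{proof}

\subsection{Tame vector fields}
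To apply \pref{flat}, we will move the points $y$ that form a good pair with $x$
a short distance along the field $\omega_w(W_x)$. We must show that some of them
again form a good pair with $x$. This requires some regularity of the field.

For a measurable vector field $Y:A\to\R^n$ on a subset $A\subset K$, set
$$\Delta Y(a,b)=\xi^+_{ab}(Y(b))-\xi^-_{ab}(Y(a)).$$
We call $Y$ {\bf tame} if it is bounded and $|\Delta Y(a,b)|\leq C\,d(a,b)$
almost everywhere on $A\times A$, for some $C$. Sums of tame fields are tame. So
is the product of a tame field with a Lipschitz function $c$, since
$$\Delta(cY)(a,b)=c(a)\Delta Y(a,b)+(c(b)-c(a))\,\xi^+_{ab}(Y(b)).$$
A property holds {\bf piecewise} on $A$ if, up to a null set, $A$ is a countable
union of measurable sets on which it holds. Taking $a'=b'=z$ in \eqref{var}, we
see that for every $z\in X$
\begin{equation}\label{monotone}
\Delta W_z\geq0\quad\text{almost everywhere}.
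\end{equation}

The second part of the next lemma adapts Minty's trick for monotone operators.

\begin{lem}\label{expand}
Assume that $\Delta Y(a,b)\geq-C\,d(a,b)$ almost everywhere on $A\times A$.
\begin{enumerate}
\item Almost all of $A$ is covered by countably many compact sets $A'\subset A$
on which $Y$ is continuous and has the following property. If $a,b\in A'$,
$t>0$, and $a',b'\in X$ satisfy $\ell_aa'=tY(a)$ and $\ell_bb'=tY(b)$, then
\begin{equation}\label{colip}
d(a',b')\geq(1-Ct)\,d(a,b).
\end{equation}
\item Assume, in addition, that for almost every $a\in A$ we have
$Y(a)/j\in\ell_a(K)$ for infinitely many integers $j>0$. Then $Y$ is piecewise
tame, and $a\mapsto N_a(Y(a))$ is piecewise Lipschitz.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose compact sets $A'$ on which $Y$ is continuous, and replace each by the
support of the Lebesgue measure on it. Then any $(a,b)\in A'\times A'$ is a limit
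of pairs $(a_i,b_i)\in A'\times A'$ that satisfy \eqref{var} and the assumed
inequality. By continuity, $\ell_{a_i}a'-tY(a_i)$ and $\ell_{b_i}b'-tY(b_i)$ tend
to $0$. So
$$d(a',b')\geq d(a_i,b_i)+t\,\Delta Y(a_i,b_i)-o(1),$$
which gives \eqref{colip}.

(2) Fix $A'$ and $t=1/j$ with $Ct<1$. By \eqref{colip}, the compact set
$$\{(a',a)\in K\times A':\ell_aa'=tY(a)\}$$
is the graph of a Lipschitz map $\pi:a'\mapsto a$ between subsets of $\R^n$. By
assumption, the images of these countably many maps cover almost all of $A$. By
(L2), it suffices to consider a set on which $\pi$ has a Lipschitz right inverse
$e$. There the function $tN_a(Y(a))=d(a,e(a))$ is Lipschitz. Moreover,
\eqref{var} gives $t\,\Delta Y(a,b)\leq d(e(a),e(b))$ almost everywhere. This is
the missing upper bound.
\end{proof}

\begin{lem}\label{tame}
Let $x\in K$ and let $w\in V$ be smooth. The field $Z=\omega_w(W_x)$ is piecewise
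tame on $A=\{y\in K:(W_x(y),w)\in\Omega\}$.
\end{lem}

\begin{proof}
The field $W_x$ has no zeros on $A$. By \lref{properties}(2), the vectors
$W_{z_k}(y)$ span $\R^n$ for every $y$. After a countable decomposition of $A$,
we thus have radial fields $Y_1=W_x,Y_2,\dots,Y_n$ that form a basis at each
point of $A$. For $c\in\R^n$ put $Y^c=\sum c_iY_i$.

By \pref{good}, for almost all $y$ the origin is a density point of $\ell_y(K)$.
For such $y$, almost every $u\in\R^n$ satisfies $u/j\in\ell_y(K)$ for infinitely
many $j$. By Fubini's theorem, $Y^c$ satisfies the additional assumption of
\lref{expand}(2) for all $c$ in a set $S$ of full measure.

If $c\in S$ has positive entries, then $\Delta Y^c\geq0$ by \eqref{monotone}, and
so $Y^c$ is piecewise tame. These vectors $c$ span $\R^n$. Hence every $Y^c$ is
piecewise tame. Now we can apply \lref{expand}(2) once more, on each set where
$Y^c$ is tame. It shows that $y\mapsto N_y(Y^c(y))$ is piecewise Lipschitz for
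every $c\in S$.

For each $y\in A$ there is an isomorphism $E_y:\R^n\to V$, unique up to
composition with $H$, such that $N_y(Y^c(y))=N(E_yc)$ for all $c$. After a further
countable decomposition of $A$, we can choose all $E_y$ in one of the sets
$\Sigma$ of \lref{frame}. Then $y\mapsto E_y$ is piecewise Lipschitz. The
coefficient vector of $Z(y)$ in the basis $Y_i(y)$ is
$$E_y^{-1}\,\omega_w(E_ye_1),$$
where $e_1$ is the first standard basis vector. Since $(E_ye_1,w)\in\Omega$, this
vector is a piecewise Lipschitz function of $y$. Thus $Z$ is piecewise tame.
\end{proof}

\subsection{Proof of \tref{tech}}
Let $T$ be the set of all $(x,y,w)\in K\times K\times V$ with
$$x\in G_y,\qquad N(w)\leq1,\qquad(W_x(y),w)\in\Omega.$$
On $T$ consider the function $Z=\omega_w(W_x(y))$. It satisfies $N_y(Z)\leq1$.

Fix $y$ as in \pref{good}. On $G_y$, the Lipschitz map
$x\mapsto W_x(y)=-\ell_yx$ has invertible differentials. So both images and
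preimages of null sets are null sets. The image of $G_y$ has density $1$ at the
origin, and therefore meets every cone of positive measure in a set of positive
measure. By \lref{omega}, the slice of $T$ over $y$ has positive measure, and the
distribution of $Z$ on this slice is a finite, absolutely continuous measure.
Using the density of $\ell_y(G_y)$ again, we see that the part of the slice where
$sZ\notin\ell_y(G_y)$ has measure tending to $0$ as $s\to0$.

Integrating over $y$, we conclude that $T$ has positive measure and that the
measure of
$$T_s=\{(x,y,w)\in T:sZ\notin\ell_y(G_y)\}$$
tends to $0$ with $s$. Choose $s_j\downarrow0$ so fast that
$T\setminus\bigcup_jT_{s_j}$ has positive measure. By Fubini's theorem we can fix
$x$, $w$ and a set $A\subset K$ of positive measure such that $(x,y,w)$ lies in
this difference for all $y\in A$. By \lref{tame} and \lref{expand}(1), we may
assume that $A$ is compact and that the field $Z$ satisfies \eqref{colip} on $A$.

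Let $j$ be large. For every $y\in A$ choose $y'\in G_y$ with
$\ell_yy'=s_jZ(y)$, and let $A_j\subset K$ be the set of the chosen points. By
\eqref{colip}, the assignment $y'\mapsto y$ is a $(1-Cs_j)^{-1}$-Lipschitz map of
$A_j$ onto $A$. For the outer Hausdorff measure of $X$ this gives
$$\mathcal H^n(A_j)\geq(1-Cs_j)^n\,\mathcal H^n(A).$$
On the other hand, $A_j$ lies in the closed $s_j$-neighborhood of the compact set
$A$ in $K$. Since $\mathcal H^n(K)<\infty$, we have
$\mathcal H^n(A_j\setminus A)\to0$. As $\mathcal H^n(A)>0$, the set $A_j$ meets
$A$ for large $j$.

So there are $y,y'\in A$ with $y'\in G_y$ and
$\ell_yy'=\omega_{s_jw}(W_x(y))$. By the definition of $T$ we also have
$x\in G_y\cap G_{y'}$ and $(W_x(y),s_jw)\in\Omega$. Now \pref{flat} applies to
$x,y,y'$, and \tref{tech} is proved.\qed

\section{The conclusion}\label{conclusion}

\subsection{Existence of non-Euclidean pieces}
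We use the following criterion (\cite[II.1.7]{BH}). For $\kappa\leq0$, a geodesic
space is CAT($\kappa$) if and only if the Alexandrov upper angles of every
triangle are at most the angles of its comparison triangle in the plane of
curvature $\kappa$. The next lemma is a variant, for Lipschitz discs, of the
observation from \cite{FLS} quoted in the introduction.

\begin{lem}\label{euclid}
A Busemann space $X$ without non-Euclidean pieces is CAT(0).
\end{lem}

\begin{proof}
Consider a triangle $pxy$. We may assume that $p$ is not on the geodesic
$c(s)=\sigma_s(x,y)$, since otherwise the comparison angle at $p$ is $\pi$. Put
$l=d(x,y)$, $r(s)=d(p,c(s))$ and
$$\theta(s)=\int_0^s\frac{\sqrt{l^2-(r')^2}}{r}.$$
The plane curve with polar coordinates $(r,\theta)$ has length $l$. If
$\theta(1)\geq\pi$, then $l\geq r(0)+r(1)$, which we have excluded. So
$\theta(1)<\pi$, and $\theta(1)$ is at most the comparison angle at $p$.

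Let $F(s,t)=\sigma_t(p,c(s))$ and $\rho=d(p,F)=t\,r(s)$. By \lref{slice},
$q=\md F$ is Euclidean almost everywhere. The quadratic form $q^2-d\rho^2$ is
non-negative and vanishes on $\partial_t$, so it is a multiple of $ds^2$. Since
$q(\partial_s)\leq tl$ by \eqref{convex}, we obtain
$$q^2\leq d\rho^2+t^2(l^2-(r')^2)\,ds^2=d\rho^2+\rho^2d\theta^2.$$
For small $\epsilon>0$, regard $(\rho,\theta+\epsilon s)$ as polar coordinates.
This identifies $[0,1]\times(0,1]$, in a locally bi-Lipschitz way, with a plane
domain. Together with the origin, the domain contains a small convex circular
sector of angle $\theta(1)+\epsilon$. In these coordinates $\md F$ is bounded by
the Euclidean norm almost everywhere, so $F$ is $1$-Lipschitz on the sector. It
maps the two bounding radii isometrically into the sides $px$ and $py$. Hence the
upper angle at $p$ is at most $\theta(1)+\epsilon$. Let $\epsilon\to0$.
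\end{proof}

\subsection{Proof of \tref{main}}
A convex subset of a CAT(0) space is CAT(0), and a triangle in a non-Euclidean
normed plane is not (\cite[II.1.14]{BH}). Conversely, let $X$ be a
finite-dimensional Busemann space that is not CAT(0). By \lref{euclid}, it
contains a non-Euclidean piece. The dimensions of all pieces are bounded, by
\lref{top} applied to a Lipschitz extension of $z\mapsto z-y$. So there is a
non-Euclidean piece of maximal dimension, and \tref{tech} provides a
non-Euclidean flat triangle.\qed

\subsection{Proof of \tref{negative}}
The vertices of a flat triangle give equality in \eqref{mid} and do not lie on
one geodesic. So the first statement follows from \tref{main}.

A CAT($\kappa$) space clearly has Busemann curvature $\leq\kappa$. Conversely, let
$X$ have Busemann curvature $\leq\kappa<0$. Then it has negative Busemann
curvature, and hence is CAT(0). Given a triangle $pxy$, let $\alpha_j$ be the
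comparison angle at $p$, in curvature $\kappa$, of the triangle with vertices $p$,
$\sigma_{2^{-j}}(p,x)$ and $\sigma_{2^{-j}}(p,y)$. The curvature assumption says
that $\alpha_{j+1}\leq\alpha_j$. Since $X$ is CAT(0), the $\alpha_j$ converge to
the upper angle at $p$ (\cite[II.3.1]{BH}). So this angle is at most $\alpha_0$,
and $X$ is CAT($\kappa$).\qed

\subsection{An infinite-dimensional example}\label{example}

\begin{prop}
There is a compact geodesic space of negative Busemann curvature that is not
CAT(0).
\end{prop}

\begin{proof}
We use conformal changes by convex functions, as in \cite{LS}. Let $(M,g)$ be a
Hadamard manifold, $B$ a closed ball of radius $R$ around a point $o$, and
$u=d(o,\cdot)^2$. Since $\operatorname{Hess}u\geq2g$, the complete metric
$g_\epsilon=e^{2\epsilon u}g$ has negative sectional curvature for $\epsilon>0$.
The set $B$ is a ball for $g_\epsilon$ as well. With respect to $g$, a
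$g_\epsilon$-geodesic $\gamma$ in $B$ has acceleration at most
$C\epsilon|\gamma'|^2$. For small $\epsilon$ it follows that
$(u\circ\gamma)''\geq|\gamma'|^2$, and hence that
$$(x,x')\mapsto d_g(x,x')+C\epsilon\,u(x')$$
is convex on $(B,g)\times(B,g_\epsilon)$. So $d_g(x,x')\leq C\epsilon R^2$ on the
closed convex hull of the diagonal. Given $\delta>0$, we can therefore choose
$\epsilon$ with the following property.
\begin{itemize}
\item[($*$)] If the second components of three points of this hull lie on a
geodesic, then one of the first components is $\delta$-close to the geodesic
between the other two.
\end{itemize}
Rescaling the second factor does not affect ($*$).

Fix $\eta>0$. Start with $M_0=\R^2$ and its closed unit disc $D_0$. Given a compact
set $D_k\subset M_k$, choose a ball $B_k\supset D_k$ and apply the construction
with $\delta=2^{-k}$. Let $M_k'$ be $M_k$ with the metric $g_\epsilon$, rescaled so
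that the copy $B'_k\subset M_k'$ of $B_k$ has diameter at most $2^{-k}\eta$. Set
$M_{k+1}=M_k\times M_k'$, and let $D_{k+1}$ be the diagonal copy of $D_k$. In the
limit we obtain a diagonal copy of $D_0$ in the compact $\ell^2$-product
$D_0\times B_0'\times B_1'\times\cdots$. Let $X$ be its closed convex hull.

Now replace the norm on the factor $D_0$ by a fixed strictly convex non-Euclidean
one. The geodesics do not change, and $X$ is a compact Busemann space. If three
points of $X$ give equality in \eqref{mid}, then so do their projections to each
negatively curved factor $M'_k$. Thus these projections lie on a geodesic. Applying
($*$) and letting $k\to\infty$, we see that the three points lie on a geodesic in
$X$. So $X$ has negative Busemann curvature.

As $\eta\to0$, the spaces $X$ converge in the Gromov--Hausdorff sense to the disc
$D_0$ with the non-Euclidean norm. Hence they are not CAT(0) for small $\eta$.
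\end{proof}

\end{document}
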